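# A lower bound theorem for general polytopes, and Björner's partial unimodality conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** In each dimension $d$, we determine the minimum number of $k$-faces of a $d$-polytope with $n$ vertices up to an additive constant for every $n$, and exactly for almost all $n$ with $dn$ even. We prove Kalai's Generalized Upper Bound Conjecture when the cyclic polytope in it has at least $2d^4$ vertices. We also find the sharp bounds on the ratio of any two face numbers of a $d$-polytope. This proves Björner's conjecture that the $f$-vector of every polytope increases on its first quarter and decreases on its last quarter.

## 1. Introduction

Throughout, $d\ge3$, and $f_k(P)$ is the number of $k$-faces of a $d$-polytope $P$, with $f_d(P)=1$. We put
$$m=\lfloor d/2\rfloor,\qquad c=\lceil d/2\rceil,\qquad \rho_k=\frac12\left[\binom mk+\binom ck\right].$$
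Let $\mu_k(n)$ be the minimum of $f_k(P)$ over all $d$-polytopes with $n$ vertices.

### Previous results

**Few vertices.** Grünbaum [13, §10.2] conjectured the value of $\mu_k(n)$ for $n\le 2d$. Xue [23] proved the conjecture, and Pineda-Villavicencio, Wang and Yost [21] refined her theorem. The furthest result of this kind for general $d$ and $k$, by Pineda-Villavicencio and Wang [20], treats $n\le3d-1$. More is known in low dimensions, for edges [19], and for facets through the Upper Bound Theorem.

**Any number of vertices.** Answering a question of Bárány, Hinman [14] proved $f_k\ge\rho_kf_0$. He later improved this to $f_k\ge\rho_kf_0+\binom{d-1}{k-1}$ and showed that the constant $\rho_k$ is optimal [15].

**Kalai's conjecture.** Let $C_d(p)$ be the cyclic $d$-polytope with $p$ vertices. Kalai [17] proved that a simplicial $d$-polytope with at least as many facets as $C_d(p)$ has at least as many faces of every dimension. His Generalized Upper Bound Conjecture of 1991 asserts this for all polytopes. It is recorded as open in [15, 16].

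**Björner's conjecture.** The $f$-vector of a polytope need not be unimodal. Björner conjectured that it always increases on its first quarter and decreases on its last quarter; see [25, Lecture 2]. He proved this for simplicial polytopes [4].

### New results

Every integer $N\ge1$ has a unique expansion
$$N=\sum_{i=r}^m\binom{a_i}{i},\qquad a_m>\dots>a_r\ge r\ge1. \tag{1}$$
For $0\le l\le m$ put
$$\partial_l(N)=\sum_{i=r}^m\binom{a_i-m+l}{i-m+l},$$
where terms with negative lower index are zero. Put $\partial_l(N)=0$ for $N\le 0$. The function $\nu(N)=N+\partial_{c-1}(N)$ is strictly increasing. Let $N(n)$ be the largest $N$ with $\nu(N)\le n$. For $1\le k\le d-1$ define
$$L_k(n)=\rho_kn+\sum_{l=0}^{m-1}w_{l,k}\,\partial_l(N(n)),\qquad w_{l,k}=\binom{d-1-l}{k-1}-\binom l{k-1}\ge0 .$$
All implied constants below depend only on $d$.

**Theorem A (lower bound theorem).** *Let $d\ge4$.*

1. *For all $n\ge d+1$ and $1\le k\le d-1$, we have $\mu_k(n)=L_k(n)+O(1)$.*
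2. *For all but $O(x^{1-1/m})$ of the integers $n\le x$ with $dn$ even, $\mu_k(n)=L_k(n)$ for all $1\le k\le d-1$. For these $n$, a single simple polytope attains all the minima, and for $1\le k\le c$ every minimiser of $f_k$ is simple.*

**Theorem B (Kalai's conjecture for $p\ge 2d^4$).** *Let $p\ge2d^4$, and let $Q$ be any $d$-polytope with $f_{d-1}(Q)\ge f_{d-1}(C_d(p))$. Then $f_k(Q)\ge f_k(C_d(p))$ for all $k$. If equality holds for some $k$ with $m-1\le k\le d-2$, then $Q$ is simplicial.*

**Theorem C (ratios of face numbers).** *Every $d$-polytope satisfies*
$$\frac{f_0}{\rho_0}\le\frac{f_1}{\rho_1}<\frac{f_2}{\rho_2}<\dots<\frac{f_c}{\rho_c}.$$
*For $0\le r<s\le d-1$, the infimum of $f_s/f_r$ over all $d$-polytopes is $\rho_s/\rho_r$ if $s\le c$, and is $0$ otherwise.*

Duality then gives the suprema, so all homogeneous linear inequalities between two face numbers are determined. The case $r=0$ is Hinman's theorem.

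**Corollary D (Björner's conjecture).** *Every $d$-polytope satisfies*
$$f_0<f_1<\dots<f_{\lceil (d-1)/4\rceil}\qquad\text{and}\qquad f_{\lfloor3(d-1)/4\rfloor}>\dots>f_{d-2}>f_{d-1}.$$
*Neither range can be extended, in any dimension.*

Kalai's conjecture for $p<2d^4$, and the exact value of $\mu_k(n)$ for the remaining $n$, are not settled here.

All these results rest on the following decomposition. For a set family $\mathcal F$, let $\mathcal F^{(s)}$ denote its members of size $s$.

**Theorem E.** *For every $d$-polytope $P$ there are finitely many triples $(X_\alpha,Y_\alpha,\mathcal F_\alpha)$ such that:*

- *$Y_\alpha\subset X_\alpha$, with $|Y_\alpha|=j_\alpha\le m$ and $|X_\alpha|=d+1-j_\alpha$;*
- *$\mathcal F_\alpha$ is a family of subsets of $X_\alpha$, closed under supersets, with $Y_\alpha\notin\mathcal F_\alpha$;*
- *$f_k(P)=\sum_\alpha|\mathcal F_\alpha^{(k+1)}|$ for $0\le k\le d$.*

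*For one index, $\alpha=0$, we have $j_0=0$ and $\mathcal F_0$ consists of all nonempty subsets of $X_0$.*

The proof adapts Kalai's symmetric algebraic shifting [17] to a module that replaces the Stanley–Reisner ring. For rational polytopes this module is essentially the equivariant Chow homology of the toric variety [8], which is closely related to Minkowski weights [12]. We show that it is a quotient of combinatorial intersection cohomology. This is an analogue of the lifting of algebraic cycles to intersection homology [1].

## 2. The face module

Let $V=\mathbb R^{d+1}$ and place $P$ at height one. From now on, faces are nonempty and include $P$. For a face $F$, let $\hat F$ be the cone over $F$, and let $V_F$ be its linear span. Put
$$\operatorname{cod}F=d-\dim F=\dim V/V_F,\qquad S=\operatorname{Sym}V,\qquad A_F=\operatorname{Sym}(V/V_F).$$

The ring $S$ acts on distributions on $V\setminus\{0\}$, with a vector acting as a directional derivative. Let $\delta_F$ be Lebesgue measure on $\hat F$. For $u\in V_F$, the divergence theorem gives
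$$u\,\delta_F=\sum_{G\text{ facet of }F}\langle u,n_{G,F}\rangle\,\delta_G, \tag{2}$$
where $n_{G,F}\in V_F$ is the inner unit normal of $\hat G$ in $\hat F$. The sum is empty if $F$ is a vertex. Define
$$M=\sum_F S\,\delta_F .$$
This module is graded by minus the degree of homogeneity. Thus $\deg\delta_F=\operatorname{cod}F$, and $V$ acts with degree one.

**Lemma 1.** *Every element of $M$ has a unique expression $\sum_Fp_F\delta_F$ with $p_F\in\operatorname{Sym}(V_F^\perp)$. Its support is the union of the sets $\hat F\setminus\{0\}$ with $p_F\ne0$.*

*Proof.* Existence follows from (2) by induction on $\dim F$. Let $F$ be maximal with $p_F\neq0$. Near a relative interior point of $\hat F$, the sum equals $p_F\delta_F$. This is a nontrivial transversal derivative of Lebesgue measure on a subspace, so it is nonzero there. Uniqueness and the description of the support follow. ∎

Listing the faces by increasing dimension therefore gives a filtration of $M$ by submodules, with successive quotients
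$$A_F(-\operatorname{cod}F),\quad\text{one for each face }F. \tag{3}$$

Call a set $\mathcal U$ of faces *open* if it is closed under passing to larger faces. For open $\mathcal U$ put
$$\mathcal M(\mathcal U)=M\Big/\sum_{F\notin\mathcal U}S\delta_F=\bigoplus_{F\in\mathcal U}\operatorname{Sym}(V_F^\perp)\,\delta_F ,$$
where the direct sum is one of vector spaces. Restriction just drops summands, so $\mathcal M$ is a flabby sheaf of graded $S$-modules: all its restriction maps are onto.

The stalk at $F$ is $\mathcal M_F=\mathcal M(\{G:G\supseteq F\})$. If $u\in V_F$ and $G'\supseteq F$ is a facet of $G$, then $\langle u,n_{G',G}\rangle=0$. By (2), $V_F$ annihilates $\mathcal M_F$. Hence $\mathcal M_F$ is an $A_F$-module.

## 3. A Lefschetz property

**Proposition 2.** *Let $W\subset V$ be a hyperplane with $W\cap\hat P=\{0\}$. Let $\ell\in V\setminus W$, and put $\overline M=M/WM$. Then*
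$$\overline M_{d-j}=\ell^{\,d-2j}\,\overline M_j\qquad\text{for all integers }j\le m .$$
*Moreover $\ell^d\delta_P\notin WM$, and $M$ is generated in degrees at most $m$.*

*Proof.* After changing the sign of $\ell$ if necessary, $P'=(\hat P-\ell)\cap W$ is a polytope projectively equivalent to $P$. Its normal fan $\Sigma$ in $W^*$ has one cone for each face $F$, and the subfans are our open sets. The polynomial functions on the cone of $F$ form the ring $\operatorname{Sym}(W/(W\cap V_F))=A_F$.

If $w$ is the vertex of $P'$ corresponding to a vertex $v$ of $P$, then $\ell+w\in V_v$, so $-\ell=w$ in $A_v$. Thus $W$ acts by global linear functions, and $-\ell$ acts as the support function of $P'$.

We use the intersection cohomology sheaf $\mathcal L$ of $\Sigma$ [2, 7], graded so that linear functions have degree one. It has the following properties.

- It is a flabby sheaf of graded modules over the conewise polynomial functions.
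- Each stalk $\mathcal L_F$ is a free $A_F$-module, and $\mathcal L_P=\mathbb R$ in degree zero.
- The space $IH=\mathcal L(\Sigma)/W\mathcal L(\Sigma)$ lies in degrees $0,\dots,d$. By Karu's hard Lefschetz theorem [18], the map $\ell^{d-2j}:IH_j\to IH_{d-j}$ is bijective for $j\le m$.

For the first assertion it suffices to construct a graded $S$-linear surjection $\mathcal L(\Sigma)\to M$.

*Step 1: a morphism $\psi:\mathcal L\to\mathcal M$.* Write $F^+=\{G:G\supsetneq F\}$. Send $1\in\mathcal L_P$ to $\delta_P$, and proceed by induction on $\operatorname{cod}F$. The module $\mathcal L_F$ is free over $A_F$, and $\mathcal M_F\to\mathcal M(F^+)$ is onto. So the composite $\mathcal L_F\to\mathcal L(F^+)\to\mathcal M(F^+)$ lifts to a graded map $\mathcal L_F\to\mathcal M_F$.

*Step 2: for each $F$ there is a homogeneous $s_F\in\mathcal L_F$ that vanishes on $F^+$ and satisfies $\psi(s_F)=\delta_F$.* Take $s_P=1$. For $F\ne P$, choose a face $G$ of which $F$ is a facet, and assume $s_G$ has been constructed.

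Since $G$ is minimal in $F^+$, the section $s_G$ extends by zero to $F^+$. By flabbiness it extends further to some $s\in\mathcal L_F$ of degree $\operatorname{cod}F-1$. The difference $\psi(s)-\delta_G$ lies in the kernel $A_F\delta_F$ of $\mathcal M_F\to\mathcal M(F^+)$. That kernel is zero in degree $\operatorname{cod}F-1$, so $\psi(s)=\delta_G$.

Put $s_F=n_{F,G}\,s$. The vector $n_{F,G}\in V_G$ annihilates $\mathcal L_G$, and $s$ is zero in all other stalks over $F^+$. Hence $s_F$ vanishes on $F^+$. By (2), $\psi(s_F)=\delta_F$ in $\mathcal M_F$.

*Step 3: surjectivity.* Extend $s_F$ by zero to the open set of faces not properly contained in $F$, and then extend it to $\Sigma$. The image of this global section is $\delta_F$ modulo $\sum_{G\subsetneq F}S\delta_G$. By induction on $\dim F$, every $\delta_F$ lies in the image of $\mathcal L(\Sigma)$.

This proves the first assertion. It gives $\overline M_i=\ell\,\overline M_{i-1}$ for $i>m$, so $M$ is generated in degrees at most $m$.

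Finally, let $\lambda$ be a linear form with kernel $W$ that is positive on $\hat P\setminus\{0\}$. Let $\varphi\ge0$ be a nonzero smooth function with compact support in $(0,\infty)$. The support of $\varphi\circ\lambda$ meets $\hat P$ in a compact set, so elements of $M$ can be paired with it. This pairing vanishes on $WM$ and is positive on $\delta_v$ for each vertex $v$. Hence $\ell^d\overline M_0=\overline M_d\ne0$. Since $M_0=\mathbb R\delta_P$, we get $\ell^d\delta_P\notin WM$. ∎

## 4. Shifting: proof of Theorem E

Choose minimal homogeneous generators of $M$. Write $M=E/K$, where $E=\bigoplus_\alpha Se_\alpha$ is free and $\deg e_\alpha=j_\alpha\le m$. The only generator of degree zero is $e_0$, which maps to $\delta_P$.

Given a basis $\theta_1,\dots,\theta_{d+1}$ of $V$, order the *terms* $\theta^ae_\alpha$ of each degree reverse lexicographically. That is, $\theta^ae_\alpha>\theta^be_\beta$ if $a_i<b_i$ at the first index where $a$ and $b$ differ. When $a=b$, use a fixed order of the generators.

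Call a term *standard* if it is not the leading term of a homogeneous element of $K$. The standard terms form a basis of $M$, and divisors of standard terms are standard. Modulo $K$, every nonstandard term is a combination of smaller standard terms.

In each degree, the terms in $(\theta_1,\dots,\theta_{r-1},\theta_r^a)E$ are smaller than all other terms. Therefore:

> **(R)** The standard terms in $(\theta_1,\dots,\theta_{r-1},\theta_r^a)E$ form a basis of $(\theta_1,\dots,\theta_{r-1},\theta_r^a)M$.

**Lemma 3.** *The basis can be chosen so that:*

1. *$W=\operatorname{span}(\theta_1,\dots,\theta_d)$ meets $\hat P$ only in $0$;*
2. *$\theta_1,\dots,\theta_{\operatorname{cod}F}$ is a basis of $V/V_F$ for every face $F$;*
3. *in a standard term of degree at most $d+1$, replacing a factor $\theta_r$ by $\theta_s$ with $s<r$ gives a standard term.*

*Proof.* Condition 1 holds on a nonempty Euclidean open set of bases, and condition 2 on a nonempty Zariski open set. It suffices to show that condition 3 holds on a nonempty Zariski open set. This is Galligo's theorem on generic initial ideals [9, §15.9]. We recall the argument to show that it applies to modules.

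Fix a basis and a degree $q\le d+1$, and let $b=\dim K_q$. A change of basis amounts to replacing $K_q$ by $gK_q$, where $g\in GL(V)$ acts on coefficients and fixes the $e_\alpha$. Order the wedge products of $b$ distinct terms lexicographically, writing each in decreasing order. Let $\omega$ be the largest one that occurs in $\bigwedge^b(gK_q)$ for some $g$. For generic $g$, the leading terms of $gK_q$ then span the subspace $J$ with $\bigwedge^bJ=\mathbb R\omega$.

Consider the orbit of $K_q$ under $GL(V)$ and rescalings of the $e_\alpha$. No wedge larger than $\omega$ occurs for any subspace in the closure of this orbit. The closure contains $J$, as one sees by rescaling with weights that induce our order in degree $q$. It therefore contains $uJ$, where $u$ is the substitution $\theta_s\mapsto\theta_s+\lambda\theta_r$ with $s<r$.

But $u\omega$ is $\omega$ plus larger wedges, so $uJ=J$. Differentiating at $\lambda=0$ shows that nonstandard terms stay nonstandard when a factor $\theta_s$ is replaced by $\theta_r$. This is condition 3 in degree $q$. ∎

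Fix such a basis for the rest of the paper.

**Lemma 4.** *For $0\le i\le d$, the $\delta_F$ with $\operatorname{cod}F=i$ form a basis of $\big(M/(\theta_1,\dots,\theta_{i-1})M\big)_i$.*

*Proof.* The case $i=0$ is clear. For $i\ge1$, consider the Koszul homology of $\theta_1,\dots,\theta_{i-1}$ on a quotient $A_F(-q)$ in (3), where $q=\operatorname{cod}F$.

If $q\ge i-1$, the sequence is regular. The first homology is then zero, and the zeroth is a polynomial ring in $q-i+1$ variables with its generator in degree $q$. If $q<i-1$, the zeroth homology lies in degree $q$ and the first in degree $q+1<i$.

So in degree $i$ the first homology always vanishes. The zeroth is $\mathbb R\delta_F$ if $q=i$, and is zero otherwise. The long exact sequences of the filtration give the claim. ∎

*Proof of Theorem E.* By Lemma 4 and (R), $f_{d-i}(P)$ is the number of standard terms
$$\theta_{a_1}\cdots\theta_{a_r}e_\alpha,\qquad r=i-j_\alpha,\quad i\le a_1\le\dots\le a_r\le d+1. \tag{4}$$

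Fix $\alpha$ and write $j=j_\alpha$. Put $X_\alpha=\{j+1,\dots,d+1\}$ and $Y_\alpha=\{j+1,\dots,2j\}$. For $B=\{b_1<\dots<b_r\}\subseteq X_\alpha$, put
$$\tau(B)=\theta_{b_1+r-1}\,\theta_{b_2+r-2}\cdots\theta_{b_r}\,e_\alpha .$$
This is a bijection from the $r$-subsets of $X_\alpha$ to all terms of the form (4) with this $\alpha$ and $r$. Define
$$\mathcal F_\alpha=\{X_\alpha\setminus B:\ \tau(B)\text{ is standard}\}.$$
Since $|X_\alpha\setminus B|=d-i+1$, the formula for $f_k(P)$ holds.

The term $\tau(B\setminus\{b_s\})$ arises from $\tau(B)$ by deleting the $s$th factor and lowering the index of each earlier factor by one. By Lemma 3, it is standard if $\tau(B)$ is. So $\mathcal F_\alpha$ is closed under supersets.

Next, $\tau(X_\alpha\setminus Y_\alpha)=\theta_{d+1}^{d+1-2j}e_\alpha$ has degree $d-(j-1)$. By Proposition 2, its image lies in $\theta_{d+1}^{d+2-2j}M_{j-1}+WM$. It is therefore congruent modulo $K$ to a combination of smaller terms. Hence $Y_\alpha\notin\mathcal F_\alpha$.

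Finally, all terms of degree $d$ smaller than $\theta_{d+1}^de_0$ lie in $WE$. By Proposition 2, $\theta_{d+1}^de_0$ is standard. By Lemma 3, so is every term $\theta^ae_0$ of degree at most $d$. Thus $\mathcal F_0$ contains every nonempty subset of $X_0$. ∎

## 5. Proofs of Theorem C and Corollary D

The number of $(k+1)$-subsets of $X_\alpha$ not contained in $Y_\alpha$ is $b_{j_\alpha}(k)$, where
$$b_j(k)=\binom{d+1-j}{k+1}-\binom j{k+1}=\sum_{a=j}^{d-j}\binom ak .$$
This number is positive for $j\le m$ and $0\le k\le c$.

A ranked poset has the *normalized matching property* if the upper shadow of any subset of a level occupies at least as large a fraction of the next level. By the theorem of Harper and of Hsieh and Kleitman [10, §4.6], a product of two posets with this property and with log-concave level sizes again has this property.

The subsets of $X_\alpha$ not contained in $Y_\alpha$ form the product of $2^{Y_\alpha}$ and $2^{X_\alpha\setminus Y_\alpha}\setminus\{\emptyset\}$. The theorem applies to this product, and $\mathcal F_\alpha$ is an upward closed subset of it. Hence
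$$|\mathcal F_\alpha^{(k+1)}|\,/\,b_{j_\alpha}(k)\quad\text{is nondecreasing for }0\le k\le c. \tag{5}$$

We next show that $b_j(k)/\rho_k$ is nondecreasing in $k$; compare [5, Lemma 3]. Put $s_a(k)=\binom ak+\binom{d-a}k$, so that $s_m(k)=2\rho_k$. For $a\le m$ and $k<c$, the identity $(k+1)\binom a{k+1}+k\binom ak=a\binom ak$ gives
$$(k+1)\frac{s_a(k+1)}{s_a(k)}+k=\frac d2+\Big(\frac d2-a\Big)\frac{1-q_a}{1+q_a},\qquad q_a=\binom ak\Big/\binom{d-a}k. \tag{6}$$
Here $q_a\in[0,1]$ is nondecreasing in $a$, so the right side is smallest at $a=m$. Thus $s_a(k)/\rho_k$ is nondecreasing in $k$. Since $s_a=s_{d-a}$ and $b_j=\frac12\sum_{a=j}^{d-j}s_a$, the same holds for $b_j(k)/\rho_k$.

For $k\ge1$, the right side of (6) equals $d$ at $a=0$ and is at most $c$ at $a=m$. So $b_0(k)/\rho_k$ is strictly increasing for $1\le k\le c$.

Together with (5), this shows that each $|\mathcal F^{(k+1)}_\alpha|/\rho_k$ is nondecreasing. For $\alpha=0$ it is strictly increasing from $k=1$ on. Summing over $\alpha$ gives the inequalities of Theorem C.

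For the duals of $C_d(p)$, as $p\to\infty$, we have $f_0=\Theta(p^m)$ and $f_k/f_0\to\rho_k$ [15]. We also have $f_k=\binom p{d-k}$ for $k\ge c$. This gives the stated infima and proves Theorem C. ∎

For Corollary D, note that $k<\lceil(d-1)/4\rceil$ means $4k+2\le d$. Then (6) gives
$$\frac{\rho_{k+1}}{\rho_k}\ge\frac{d/2-k}{k+1}\ge1,$$
and the last inequality is strict for $k=0$. By Theorem C, $f_k<f_{k+1}$.

Now let $k=\lceil(d-1)/4\rceil$ and $a=m$. For even $d$, the right side of (6) is $d/2\le2k$. For odd $d$, we have $q_m>0$, so the right side is less than $m+1\le2k+1$. In both cases $\rho_{k+1}<\rho_k$, so duals of large cyclic polytopes have $f_{k+1}<f_k$. The statements about the last quarter follow by duality. ∎

## 6. The cost of nonsimple vertices

The lower order terms of $L_k$ come from Macaulay's theorem, which applies to rings. The module $M$ need not be a ring, but it becomes one on restriction to the simple vertices. The next proposition combines this with a gain for each nonsimple vertex.

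An *M-sequence* is an initial segment of the Hilbert function of a commutative graded algebra generated in degree one.

**Proposition 5.** *Suppose $P$ has $n$ vertices, of which $t$ are nonsimple. There is an M-sequence $(\Gamma_0,\dots,\Gamma_m)$ with $\Gamma_m+\Gamma_{c-1}\ge n-2t$ such that, for $1\le k\le c$,*
$$f_k(P)\ge\rho_kn+\sum_{l=0}^{m-1}w_{l,k}\Gamma_l+\beta_kt,\qquad\text{where }\ \beta_k=\frac1{2d(d+1)}\binom{c-1}{k-1}.$$

*Proof.* **Step 1: one family.** Fix $\alpha$ and write $j=j_\alpha$. Let $z=z_\alpha$ be the number of singletons in $\mathcal F_\alpha$. Then $z\le d+1-2j$, and $\sum_\alpha z_\alpha=n$. For $0\le l\le d-1$ put
$$H_l^\alpha=\min\big(z,(l+1-j)_+\big),\qquad \sigma_l=H_l^\alpha+H^\alpha_{d-1-l}-z,$$
where $x_+=\max(x,0)$. Since $(l+1-j)_++(d-l-j)_+\ge z$, we have $\sigma_l\ge0$.

If $0<z<d+1-2j$, then $c-j$ and $m+1-j$ are positive and their sum exceeds $z$. In that case $\sigma_{c-1}\ge1$.

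Counting the supersets of the singletons gives
$$|\mathcal F_\alpha^{(k+1)}|\ge\sum_{b=0}^{z-1}\binom{d-j-b}k=\sum_{l=0}^{d-1}H_l^\alpha\binom{d-1-l}{k-1}.$$
Pairing $l$ with $d-1-l$ gives
$$\sum_{l=0}^{d-1}H_l^\alpha\binom{d-1-l}{k-1}=\rho_kz+\sum_{l=0}^{m-1}w_{l,k}H_l^\alpha+\sum_{l=0}^{c-1}\eta_l\,\sigma_l\binom l{k-1}, \tag{7}$$
where $\eta_l=1$ for $l<m$ and $\eta_m=\frac12$. So the surplus
$$|\mathcal F_\alpha^{(k+1)}|-\rho_kz-\sum_{l=0}^{m-1}w_{l,k}H^\alpha_l \tag{8}$$
is nonnegative.

**Step 2: the total surplus.** Put $\varepsilon_\alpha=2|\mathcal F^{(2)}_\alpha|-dz_\alpha$. Then $\varepsilon_\alpha\le d(d+1)$. Also $\sum_\alpha\varepsilon_\alpha=2f_1-dn\ge t$, because every vertex has degree at least $d$ and a nonsimple vertex has larger degree. So at least $t/(d(d+1))$ indices have $\varepsilon_\alpha>0$.

If $z=d+1-2j$, then $\mathcal F_\alpha$ consists of all sets not contained in $Y_\alpha$, and $\varepsilon_\alpha=2b_j(1)-d\,b_j(0)=0$. Thus $\varepsilon_\alpha>0$ leaves two cases.

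- If $0<z<d+1-2j$, then (8) is at least $\frac12\binom{c-1}{k-1}$ by (7).
- If $z=0$, then $\mathcal F_\alpha$ contains a pair. Counting its supersets shows that (8) is at least $\binom{d-1-j}{k-1}\ge\binom{c-1}{k-1}$.

Put $H_l=\sum_\alpha H_l^\alpha$. Summing over $\alpha$ gives
$$f_k(P)\ge\rho_kn+\sum_{l=0}^{m-1}w_{l,k}H_l+\beta_kt,\qquad H_m+H_{c-1}\ge n .$$
It remains to find an M-sequence with
$$H_l-t\le\Gamma_l\le H_l\qquad(0\le l\le m). \tag{9}$$
If $t=n$, then $(1,0,\dots,0)$ works, since $H_0=1$ and $H_l\le n$. So assume that the set $U$ of simple vertices is nonempty.

**Step 3: $H_l$ as a dimension.** Let $M'=M/(\theta_1,\dots,\theta_{d-1})M$. The singletons of $\mathcal F_\alpha$ correspond to the standard terms (4) with $i=d$. By Lemma 3 these are
$$\theta_d^{\,d-j_\alpha-b}\,\theta_{d+1}^{\,b}\,e_\alpha,\qquad0\le b<z_\alpha .$$
Exactly $H_l^\alpha$ of them are divisible by $\theta_d^{d-l}$. By (R), the subspace $\theta_d^{d-l}M'_l$ of $M'_d$ has dimension $H_l$.

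**Step 4: a ring on the simple vertices.** For each facet $J$ of $P$, let $\lambda_J$ be a linear form that vanishes on $V_J$ and is positive inside $\hat P$. For $v\in U$, the $d$ forms $\lambda_J$ with $J\ni v$ are a basis of $(V/V_v)^*$. Let $y_{J,v}\in V/V_v$ be the dual basis, and put $y_{J,v}=0$ if $v\notin J$. Let
$$R\subseteq\prod_{v\in U}A_v$$
be the graded algebra generated by the elements $y_J=(y_{J,v})_{v\in U}$. It contains the image of each $u\in V$, which is $\sum_J\lambda_J(u)y_J$.

By Lemma 1, $\mathcal M_v$ is the module of germs at $v$ of elements of $M$. Near $v\in U$, the distribution $\delta_P$ is the product of the Heaviside functions of the coordinates $\lambda_J$ with $J\ni v$, and $y_{J,v}$ acts as $\partial/\partial\lambda_J$. So $\mathcal M_v$ is the free $A_v$-module on $\delta_P$. Restriction therefore gives an $S$-linear map $\pi:M\to\prod_{v\in U}A_v$.

Let $\mathcal U$ be the open set of faces that contain a simple vertex. Then $\pi(M)\cong\mathcal M(\mathcal U)$. For $F\in\mathcal U$, the local description gives
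$$\pi(\delta_F)=\kappa_F\prod_{J\supseteq F}y_J,$$
where $\kappa_F>0$ is the square root of the Gram determinant of these $\lambda_J$. For $F\notin\mathcal U$ we have $\pi(\delta_F)=0$. Hence $\pi(M)\subseteq R$.

A monomial in the $y_J$ is zero unless the facets occurring in it share a simple vertex. If they do, they are exactly the $\operatorname{cod}F$ facets containing some $F\in\mathcal U$. So the Hilbert series of $R$ is coefficientwise at most
$$\sum_{F\in\mathcal U}\Big(\frac x{1-x}\Big)^{\operatorname{cod}F}.$$
This is the Hilbert series of $\mathcal M(\mathcal U)$. Therefore $\pi(M)=R$.

**Step 5: evaluation.** Each $A_v$ equals $\mathbb R[\theta_1,\dots,\theta_d]$. Setting $\theta_1=\dots=\theta_{d-1}=0$ and $\theta_d=1$ gives a ring homomorphism $\operatorname{ev}:R\to\mathbb R^U$. Put $\Gamma_l=\dim\operatorname{ev}(R_l)$. The graded algebra $\bigoplus_l\operatorname{ev}(R_l)$ is generated in degree one, so $\Gamma$ is an M-sequence.

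For $v\in U$ and $J\ni v$, the vector $y_{J,v}$ spans $V_e/V_v$, where $e$ is the edge at $v$ not contained in $J$. By Lemma 3, $\theta_1,\dots,\theta_{d-1}$ is a basis of $V/V_e$. So $y_{J,v}$ has a nonzero $\theta_d$-coefficient.

It follows that $\operatorname{ev}\pi(\delta_v)$ is a nonzero multiple of the unit vector at $v$ when $v\in U$. It is zero for the other vertices. The map $\operatorname{ev}\circ\,\pi$ factors through $M'$, and by Lemma 4 its kernel on $M'_d$ has dimension $t$. It maps $\theta_d^{d-l}M'_l$ onto $\operatorname{ev}(R_l)$. With Step 3, this proves (9). ∎

## 7. Proofs of Theorems A and B

### Three classical theorems

**Macaulay's theorem** (see [24, §8.5]). List the monomials of degree $m$ in $x_1,x_2,\dots$ in colexicographic order. The first $N$ of them have exactly $\partial_l(N)$ divisors of degree $l$, and any $N$ monomials of degree $m$ have at least that many. If an M-sequence has $\Gamma_l\ge\partial_l(N)$, then $\Gamma_i\ge\partial_i(N)$ for all $i\le l$.

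In particular, $\partial_l$ is nondecreasing and $\partial_l(N)=O(N^{l/m})$. Using disjoint sets of variables shows that $\partial_l(N+N')\le\partial_l(N)+\partial_l(N')$. Since $\partial_l(1)=1$, each $\partial_l$ increases in steps of at most one.

**Wegner's theorem** ([22]; see also [3]). The Kruskal–Katona inequalities hold for polytopal complexes. For $1\le i\le m$, let $\Delta_i(N)$ be the least possible number of $i$-sets contained in members of a family of $N$ sets of size $m$. In terms of (1), $\Delta_i(N)=\sum_s\binom{a_s}{s-m+i}$. Applied to the boundary of the dual of $P$, the theorem says
$$f_{d-i}(P)\ge\Delta_i(f_c(P)). \tag{10}$$
Clearly $0\le\Delta_i(N+1)-\Delta_i(N)\le2^m$.

**The Billera–Lee theorem** [6]. For each M-sequence $(g_0,\dots,g_m)$, there is a simple $d$-polytope whose $h$-vector has $h_l-h_{l-1}=g_l$ for $l\le m$. Here $h_l=h_{d-l}$ and $f_k=\sum_lh_l\binom{d-l}k$.

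### The main inequality

**Lemma 6.** *Suppose $P$ has $n\ge\nu(N)$ vertices, of which $t$ are nonsimple. Then, for $1\le k\le c$,*
$$f_k(P)\ge\rho_kn+\sum_{l=0}^{m-1}w_{l,k}\,\partial_l(N-2t)+\beta_kt .$$

*Proof.* Take $\Gamma$ from Proposition 5 and put $N'=N-2t$. It suffices to show $\Gamma_l\ge\partial_l(N')$ for $l<m$. We may assume $N'\ge1$. Then
$$\Gamma_m+\Gamma_{c-1}\ge\nu(N)-2t\ge\partial_m(N')+\partial_{c-1}(N').$$
So $\Gamma_l\ge\partial_l(N')$ for $l=m$ or for $l=c-1$. Since $c-1\ge m-1$, Macaulay's theorem finishes the proof. ∎

### The extremal polytopes

Call $N\ge1$ *regular* if $a_r>r$ in (1). Equivalently, $a_i>i$ for all $i$.

**Lemma 7.** *For regular $N$, there is a simple $d$-polytope $B_N$ with $\nu(N)$ vertices and $f_k(B_N)=L_k(\nu(N))$ for $1\le k\le d-1$. It satisfies (10) with equality.*

*Proof.* Put $u_s=a_s-s-1$, so that $u_m\ge\dots\ge u_r\ge0$. Consider the monomials $x_0^{m-s}q$, where $r\le s\le m$ and $q$ is a monomial in $x_1,\dots,x_{u_s}$. This set is closed under taking divisors. So the coefficients of
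$$g(x)=\sum_sx^{m-s}(1-x)^{-u_s}$$
up to degree $m$ form an M-sequence. Let $B_N$ be a corresponding Billera–Lee polytope, and put $H_l=h_0+\dots+h_l$.

For $l\le m$, the number $H_l$ is the coefficient of $x^l$ in $g(x)(1-x)^{-2}$, which is $\partial_l(N)$. Symmetry of $h$ gives $H_l+H_{d-1-l}=f_0$, so $f_0=\nu(N)$. For $k\ge1$ we have
$$f_k=\sum_{l=0}^{d-1}H_l\binom{d-1-l}{k-1}.$$
The pairing used in (7), now with all $\sigma_l=0$, gives $f_k=L_k(\nu(N))$.

For $k=d-i$ with $1\le i\le m$, the same sum is the coefficient of $x^i$ in $g(x)(1-x)^{-2-k}$. This coefficient is $\sum_s\binom{a_s+c}{s-m+i}$. Comparing with the case $i=m$ gives equality in (10). ∎

### Proof of Theorem B

Let $P$ be dual to $Q$, and let $t$ be its number of nonsimple vertices. Put $N=\binom{p-d+m}m$. The dual of $C_d(p)$ has $h_0+\dots+h_l=\binom{p-d+l}l=\partial_l(N)$ for $l\le m$. It therefore has the same $f$-vector as $B_N$, and $f_0(P)\ge\nu(N)$.

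The first $N$ monomials of degree $m$ are all those in $p-d+1$ variables. Delete the last $\min(2t,N)$ of them. Call a monomial in these variables *lost* if it divides none of those remaining. For $l\le m$, the number of lost monomials of degree $l$ is
$$D_l=\partial_l(N)-\partial_l(N-2t).$$
A lost monomial of degree $l<m$ has $p-d+1$ multiples of degree $l+1$, all of them lost. Each of these has at most $m$ divisors of degree $l$. Hence
$$D_{m-s}\le2t\Big(\frac m{p-d+1}\Big)^s .$$

Let $1\le k\le c$. Since $\binom{y+1}{k-1}\le k\binom y{k-1}$ for $y\ge k-1$, we have
$$w_{m-s,k}\le\binom{c-1+s}{k-1}\le c^s\binom{c-1}{k-1}.$$
Put $q=cm/(p-d+1)$. From $cm\le d^2/4$ and $p\ge2d^4$ we get $q<(2d+1)^{-2}$. Thus $q/(1-q)<1/(4d(d+1))$, and
$$\sum_{l=0}^{m-1}w_{l,k}D_l\le2t\binom{c-1}{k-1}\frac q{1-q}\le\beta_kt .$$
The last inequality is strict if $t>0$.

By Lemma 6, $f_k(P)\ge f_k(B_N)$ for $1\le k\le c$, with equality only if $P$ is simple. For $k>c$, the inequality follows from the case $k=c$, from (10), and from Lemma 7. Dualising gives the theorem. ∎

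### Proof of Theorem A

Let $P$ have $n$ vertices, of which $t$ are nonsimple, and put $N=N(n)$. For $l<m$, subadditivity gives
$$\partial_l(N)-\partial_l(N-2t)\le\partial_l(2t)=O(t^{1-1/m}).$$
By Lemma 6,
$$f_k(P)\ge L_k(n)+\beta_kt-O(t^{1-1/m})\qquad(1\le k\le c). \tag{11}$$

**Part 1.** Since $\beta_k>0$, inequality (11) gives $f_k(P)\ge L_k(n)-O(1)$ for $k\le c$.

We may assume that $n$ is large. Deleting the terms with $a_i=i$ from an expansion (1) lowers the number by at most $m$. So there is a regular $N'$ with $N-d-m\le N'\le N-d$. Because each $\partial_l$ increases in steps of at most one,
$$d\le n-\nu(N')=O(1)\qquad\text{and}\qquad f_k(B_{N'})=L_k(n)+O(1)\quad(1\le k\le d-1).$$

In particular, $f_c(P)\ge f_c(B_{N'})-O(1)$. By (10) and Lemma 7, the lower bound $f_k(P)\ge L_k(n)-O(1)$ extends to $k>c$.

For the upper bound, truncate a vertex of $B_{N'}$. This adds $d-1$ vertices and creates a simplex facet. Then stack repeatedly on simplex facets until there are exactly $n$ vertices. These $O(1)$ operations change each face number by $O(1)$.

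**Part 2.** By (11), there is an integer $T=T(d)\ge1$ such that $t>T$ implies $f_k(P)>L_k(n)$ for $1\le k\le c$. Call $N$ *good* if $N>2T$ and $\partial_{m-1}(N-2T)=\partial_{m-1}(N)$.

Suppose $n=\nu(N)$ with $N$ good. The first $N$ monomials and the first $N-2T$ monomials have the same divisors of degree $m-1$, and hence the same divisors of every lower degree. For $t\le T$, Lemma 6 therefore gives $f_k(P)\ge L_k(n)+\beta_kt$. So in all cases $f_k(P)\ge L_k(n)$ for $1\le k\le c$, with equality only if $P$ is simple.

A good $N$ is regular. Indeed, if $a_r=r$, then deleting the last term of (1) shows that $\partial_{m-1}(N-1)=\partial_{m-1}(N)-1$. So $B_N$ exists, has $n$ vertices, and attains $L_k(n)$ for every $k$. By (10) and Lemma 7, we also have $f_k(P)\ge L_k(n)$ for $k>c$.

It remains to count the exceptions. The function $\partial_{m-1}$ increases $O(x^{1-1/m})$ times up to $x$, and each increase prevents at most $2T$ integers from being good. So only $O(x^{1-1/m})$ integers $N\le x$ fail to be good.

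If $d$ is odd, then $\nu(N)=2N$ takes every positive even value. If $d$ is even, then $\nu(N)=N+\partial_{m-1}(N)$ misses only $O(x^{1-1/m})$ positive integers up to $x$. Hence all but $O(x^{1-1/m})$ of the integers $n\le x$ with $dn$ even have the form $\nu(N)$ with $N$ good. ∎
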